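\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\AEXP}{\mathsf{AEXP}(\mathrm{poly})}
\newcommand{\p}[1]{\medskip\noindent{\em #1.}}

\title[Efficient solutions and a decision algorithm]{Efficient solutions and a decision algorithm for the theory of the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether a first-order sentence is true in the curve graph of a given surface. This was previously known for existential sentences, by work of Aougab, Biringer, and Gaster. In analogy with the efficient geodesics of Birman, Margalit, and Menasco, we show that every formula with a solution has a solution in an explicit finite set of curves. We also determine the exact computational complexity of the theory.
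\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact, connected, orientable surface of genus $g$ with $h$ boundary components, and assume that $\xi=\xi(S)=3g-3+h$ is at least 2. By a \emph{curve} we mean the isotopy class of an essential, nonperipheral simple closed curve. The curve graph $\C(S)$ has one vertex for each curve, and two distinct curves are adjacent when their intersection number is zero.

Many questions about $\C(S)$ can be written as \emph{first-order formulas}. These are built from equality and adjacency using ``and,'' ``or,'' ``not,'' and quantifiers that range over curves. For each $n$ there is a formula saying that two curves have distance $n$, and for each finite graph there is a sentence saying that it is an induced subgraph of $\C(S)$. Disarlo, Koberda, and de la Nuez Gonz\'alez \cite{DKN} showed that this language is rich enough to describe the pants graph and many other graphs associated to $S$.

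Some of these questions are known to be decidable. Leasure \cite{Leasure} gave the first algorithm for distance, and others are due to Shackleton \cite{Shackleton}, Webb \cite{Webb}, Watanabe \cite{Watanabe}, Birman--Margalit--Menasco \cite{BMM}, and Bell--Webb \cite{BW}. Aougab, Biringer, and Gaster \cite{ABG} gave an algorithm that recognizes the finite induced subgraphs, and hence decides all existential sentences. As far as we know, the decision problem for the full theory has remained open. The goal of this paper is to solve it.

\begin{theorem}\label{T:decide}
There is an algorithm that takes a surface $S$, a first-order formula $\theta(y_1,\dots,y_l)$, and curves $a_1,\dots,a_l$ in $S$, and decides whether $\theta(a_1,\dots,a_l)$ holds in $\C(S)$. In particular, the first-order theory of $\C(S)$ is decidable.
\end{theorem}

\p{From geodesics to formulas} The difficulty is that each quantifier asks us to search an infinite set. Birman, Margalit, and Menasco \cite{BMM} faced this for the formula ``$x$ is the first step on a geodesic from $v$ to $w$.'' They chose a geodesic of least complexity and showed that its first step lies on an explicit finite list. Their key idea is that a curve which cannot be simplified on its own can still be simplified if other curves of the path undergo surgery along with it. We will prove an analogue of their result for an arbitrary formula, by an argument that also moves several curves at once.

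\p{Efficient curves} Fix a pants decomposition $P=\{p_1,\dots,p_\xi\}$ and, for each $j$, a curve $q_j$ that intersects $p_j$ and no other curve of $P$. The set $\mu=P\cup\{q_1,\dots,q_\xi\}$ fills $S$. The \emph{size} of a curve $a$ is
\[ \|a\|=\sum_{m\in\mu} i(a,m). \]
The curves of size at most a given number form a finite set that we can list; see Section~\ref{S:time}.

We write $d_Y$ for the subsurface projection distance of Masur and Minsky in a domain $Y$; the definitions are recalled in Section~\ref{S:setup}. Let $A$ be a finite set of curves and let $K\geq1$. We say that a curve $b$ is \emph{$K$-efficient over $A$} if, for every domain $Y$ cut by $b$, some curve $a\in A\cup\mu$ cuts $Y$ and satisfies
\[ d_Y(a,b)\leq K. \]
The curve $a$ is allowed to depend on $Y$.

\p{Existence of efficient solutions} The \emph{rank} of a formula is the depth to which its quantifiers are nested. A \emph{solution} of $\theta(x,a_1,\dots,a_l)$ is a curve $b$ for which $\theta(b,a_1,\dots,a_l)$ holds.

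\begin{theorem}\label{T:efficient}
There is a constant $c$, computable from $S$ and $\mu$, with the following property. Let $\theta(x,y_1,\dots,y_l)$ be a formula of rank at most $k$, let $a_1,\dots,a_l$ be curves, and set $A=\{a_1,\dots,a_l\}$ and $K=c(l+1)2^k$.
\begin{enumerate}
\item If $\theta(x,a_1,\dots,a_l)$ has a solution, then it has one that is $K$-efficient over $A$. If it has only finitely many solutions, then all of them are $K$-efficient over $A$.
\item Every curve $b$ that is $K$-efficient over $A$ satisfies
\[ \|b\|\leq 2^{cK^{\xi+1}}\max\{1,\|a_1\|,\dots,\|a_l\|\}. \]
\end{enumerate}
\end{theorem}

For a fixed formula, then, the smallest solution has size at most linear in the sizes of the parameters. The coefficient is doubly exponential in $k$, and we will see in Section~\ref{S:first} that this cannot be avoided.

\p{The decision algorithm} Theorem~\ref{T:decide} follows from Theorem~\ref{T:efficient} by recursion on the formula. We can test equality and adjacency of given curves, and we can evaluate Boolean combinations. To evaluate $\exists x\,\theta(x,a_1,\dots,a_l)$, we list the curves $b$ that obey the bound in Theorem~\ref{T:efficient}(2) and evaluate $\theta(b,a_1,\dots,a_l)$ for each. Universal quantifiers are handled by negation.

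We can also decide whether $\theta(x,a_1,\dots,a_l)$ has finitely many solutions, and find all of them if so. Indeed, there are infinitely many exactly when some solution differs from every curve on the list, and this is another first-order statement about given curves.

\p{Discussion of the proof} Suppose that a solution $b$ is not efficient, so that in some domain $Y$ it is far from every parameter. It is not hard to replace $b\cap Y$ by a simpler system of arcs of the same topological type. The problem is to show that the new curve is still a solution.

If $\theta$ is existential, then finitely many curves certify that $b$ is a solution, and we can try to modify these together with $b$. Once the quantifiers alternate there is no such certificate: an opponent keeps introducing new curves, and we must decide for each one whether it joins the surgery. We therefore prove a statement about surgery on any number of curves at once (Proposition~\ref{P:surgery}). Its hypothesis is that, both before and after the surgery, there is a gap in $Y$ between the curves that move and the curves that stay. Each new curve can be accommodated at the cost of halving the gap.

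\p{Complexity} Let $\AEXP$ denote the class of problems solved by an alternating Turing machine in time $2^{n^{O(1)}}$ with $n^{O(1)}$ alternations. It contains nondeterministic exponential time and is contained in exponential space.

\begin{theorem}\label{T:complexity}
For each $S$, the first-order theory of $\C(S)$ is complete for $\AEXP$ under polynomial time reductions.
\end{theorem}

The surface in Theorem~\ref{T:decide} may be part of the input, but we cannot quantify over it.

\begin{proposition}\label{P:all}
No algorithm decides whether a given sentence holds in $\C(S)$ for some closed surface $S$.
\end{proposition}

\p{Other graphs} Theorem~\ref{T:decide} passes to any graph that can be described inside $\C(S)$. The next statement covers the pants graph, the Hatcher--Thurston graph, and the graphs of separating and of nonseparating curves.

\begin{corollary}\label{C:other}
Suppose $S$ is not a torus with two boundary components. Let $\mathcal G$ be a graph whose vertices are nonempty finite sets of curves. Assume that $\mathcal G$ is invariant under the extended mapping class group, with finitely many orbits of vertices and edges. Then the first-order theory of $\mathcal G$ is decidable.
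\end{corollary}

\p{Comparison with earlier work} The closest earlier result is that of Aougab, Biringer, and Gaster \cite{ABG}. We owe to them the form of our surgery, in which a homeomorphism of a subsurface is applied to one cluster of curves. It takes the place of the cutting and pasting along an arc used in \cite{BMM}. What is new here is that this move preserves formulas with any pattern of quantifiers, and that it yields a linear bound when the parameters are held fixed. For the particular problem of finding geodesics, the bounds of \cite{BMM} are much smaller than ours.

On the side of model theory, Bering, Conant, and Gaster \cite{BCG} showed that adjacency in $\C(S)$ is a stable relation. Disarlo, Koberda, and de la Nuez Gonz\'alez \cite{DKN} proved that the whole theory is $\omega$-stable and has a relative form of quantifier elimination. These properties do not in themselves imply decidability, and we do not use them.

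The general plan of bounding quantifiers by means of a back-and-forth argument is due to Ferrante and Rackoff \cite{FR}. Theorem~\ref{T:efficient}(2) is a relative of the estimates of Choi--Rafi \cite{CR} and Watanabe \cite{Watanabe} for the intersection number of two curves, and like Watanabe we argue by induction along tight geodesics.

\section{Examples}\label{S:examples}

The examples in this section show how much can be said in the language of $\C(S)$. They give the lower bound in Theorem~\ref{T:complexity}, prove Proposition~\ref{P:all}, and reduce Corollary~\ref{C:other} to Theorem~\ref{T:decide}.

\subsection{Distances and orbits}\label{S:first}

Let $\delta_0(x,y)$ say that $x$ and $y$ are equal or adjacent, and let $\delta_{k+1}(x,y)$ be $\exists z\,(\delta_k(x,z)\wedge\delta_k(z,y))$. Then $\delta_k$ has rank $k$ and says that $d(x,y)\leq2^k$. The formula $\neg\delta_k(x,p_1)$ has solutions, since $\C(S)$ has infinite diameter \cite{MM1}. Distance is at most logarithmic in intersection number \cite{Hempel}, so the size of every solution is at least doubly exponential in $k$.

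For a natural example with alternating quantifiers, fix $n$ and ask whether there are curves $v$ and $w$ at distance $n$ such that every neighbor of $w$ is within distance $n$ of $v$. Theorem~\ref{T:decide} answers this question for any given $S$ and $n$.

Let $G$ be the group of automorphisms of $\C(S)$ induced by homeomorphisms of $S$. The next lemma is a known consequence of rigidity; compare \cite{DKN}.

\begin{lemma}\label{L:orbit}
Suppose $S$ is not a torus with two boundary components. The $G$-orbit of any finite tuple of curves is defined by a formula without parameters.
\end{lemma}

\begin{proof}
By a theorem of Aramayona and Leininger \cite{AL}, the tuple lies in a finite subgraph $\mathfrak X$ such that every injective graph map $\mathfrak X\to\C(S)$ is the restriction of an element of $G$. The formula asserts that there is such a map taking the given tuple to the tuple of free variables.
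\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:other} assuming Theorem~\ref{T:decide}]
The vertices of $\mathcal G$ have bounded cardinality, so we can represent them by tuples of a fixed length, allowing repetitions. The tuples that represent vertices form finitely many orbits, as do the pairs of tuples that represent edges. There is also a formula saying that two tuples have the same set of entries. By Lemma~\ref{L:orbit} we can thus translate each sentence about $\mathcal G$ into a sentence about $\C(S)$.
\end{proof}

\subsection{Hard sentences}

A \emph{second-order Boolean sentence} has quantifiers that range over functions $f\colon\{0,1\}^r\to\{0,1\}$, for various $r\geq0$. Functions with $r=0$ are ordinary Boolean variables. Deciding the truth of such sentences is complete for $\AEXP$ \cite{HKLV}. By adding Boolean variables we may assume that each atomic subformula has the form $f(u_1,\dots,u_r)$, where the $u_i$ are Boolean variables.

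\begin{proposition}\label{P:hard}
For each $S$, the theory of $\C(S)$ is hard for $\AEXP$.
\end{proposition}

\begin{proof}
The torus with two boundary components has the same curve graph as the sphere with five, so we may assume that Lemma~\ref{L:orbit} applies. Since $\mu$ fills, its stabilizer in $G$ is finite. Adding finitely many curves to $\mu$, we obtain a tuple $\bar c$ with trivial stabilizer. We identify $G$ with the orbit of $\bar c$, and in this way we can quantify over elements of $G$.

Let $t_0,t_1\in G$ be the Dehn twists about two curves that intersect at least twice. They freely generate a free group \cite[Theorem 3.14]{FM}. The relation $y=xt_0$ is the orbit of $(\bar c,t_0\bar c)$, and so it is given by a formula. The same goes for $y=xt_1$. Let $R_0(x,y)$ be the disjunction of these two formulas, and let $R_{j+1}(x,y)$ be
\[ \exists z\,\forall x'\,\forall y'\ \Big[\big((x',y')=(x,z)\ \vee\ (x',y')=(z,y)\big)\ \rightarrow\ R_j(x',y')\Big]. \]
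This is the standard doubling trick; see \cite{FR}. The length of $R_j$ is polynomial in $j$, and $R_j(x,y)$ says that $x^{-1}y$ is a positive word of length $2^j$ in $t_0$ and $t_1$.

Fix $e\in G$. Reading words as truth tables, we get a bijection between the functions $f\colon\{0,1\}^r\to\{0,1\}$ and the elements $z_f$ that satisfy $R_r(e,z_f)$. A Boolean variable $u$ equals 1 exactly when $z_u=et_1$.

We evaluate $f(u_1,\dots,u_r)$ by bisection. Let $(x_0,y_0)=(e,z_f)$. For $1\leq i\leq r$, freeness gives a unique $w_i$ with $R_{r-i}(x_{i-1},w_i)$ and $R_{r-i}(w_i,y_{i-1})$. Let $(x_i,y_i)$ be $(x_{i-1},w_i)$ if $u_i=0$, and $(w_i,y_{i-1})$ if $u_i=1$. Then $f(u_1,\dots,u_r)=1$ exactly when $y_r=x_rt_1$. Quantifying existentially over the $x_i$, $y_i$, and $w_i$, we express this by a formula of length polynomial in $r$.

Given a second-order Boolean sentence, we replace each quantifier over $f$ with a quantifier over the elements $z_f$ as above, replace each atomic subformula with its bisection formula, and quantify existentially over $e$. This takes polynomial time and preserves truth.
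\end{proof}

\subsection{Varying the surface}

For curves $a$ and $b$, let $\partial(a,b)$ be the set of curves that are disjoint from $a$, from $b$, and from every curve disjoint from both. This set is defined by a formula that does not depend on $S$. It is finite, since its elements are pairwise disjoint. If $a$ and $b$ intersect and fill a subsurface, it is the set of boundary curves of that subsurface.

\begin{proof}[Proof of Proposition~\ref{P:all}]
Given four curves, set $V=\partial(a,b)$ and $E=\partial(a',b')$. Say that $x\in V$ is incident to $y\in E$ if some curve intersects $x$ and $y$ and no other element of $V\cup E$. Join two distinct elements of $V$ if they are incident to a common element of $E$. This always defines a finite graph.

We claim that every nonempty finite graph $\Gamma$ arises in this way. Take a surface $W$ of genus two with one boundary curve $x_v$ for each vertex $v$ of $\Gamma$. Along $x_v$ attach a surface $W_v$ of genus two that has one further boundary curve for each edge at $v$. For each edge $vw$, glue $W_v$ to $W_w$ along a curve $y_{vw}$. In the resulting closed surface, let $a,b$ fill $W$ and let $a',b'$ fill the complement of the $y_{vw}$, which is connected. Then $V$ consists of the $x_v$ and $E$ consists of the $y_{vw}$. If we cut along all of these curves except $x_u$ and $y_{vw}$, the two remaining curves lie in the same component exactly when $u\in\{v,w\}$. This proves the claim.

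Now let $\theta$ be a sentence about graphs. The sentence ``some four curves define a nonempty graph satisfying $\theta$'' holds for some closed surface if and only if $\theta$ holds in some finite graph. The latter property is undecidable, by Trakhtenbrot's theorem for graphs; see \cite{EF}.
\end{proof}

\section{Existence of efficient solutions}

We now prove Theorem~\ref{T:efficient}. After some preliminaries, the argument has three stages. In the first we find surgeries that preserve all formulas of a given rank. In the second we show that one of these surgeries simplifies any solution that is not efficient. In the third we bound the size of an efficient curve.

\subsection{Setup: subsurface projections}\label{S:setup}

The definitions here are those of Masur and Minsky \cite[Section 2]{MM2}, except that we project to arcs as well as curves. A \emph{multicurve} is a nonempty set of pairwise disjoint curves. A \emph{domain} is a compact, connected subsurface $Y\subseteq S$ such that each boundary component of $Y$ is a curve or a component of $\partial S$, and such that $Y$ either is an annular neighborhood of a curve or has $\xi(Y)\geq1$. We allow $Y=S$. A multicurve \emph{cuts} $Y$ if it cannot be isotoped off $Y$.

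Suppose $Y$ is not an annulus. Let $\A(Y)$ be the graph whose vertices are the curves of $Y$ and the isotopy classes of essential arcs in $Y$, with edges given by disjointness. Endpoints of arcs may slide along $\partial Y$. If the multicurve $a$ cuts $Y$, we put it in minimal position with $\partial Y$ and let $\pi_Y(a)$ be the set of vertices given by the components of $a\cap Y$. When $\xi(Y)=1$ we follow the convention that $\C(Y)$ is the Farey graph, in which adjacent curves intersect once or twice.

Suppose $Y$ is an annulus. The cover $\hat S$ of $S$ corresponding to $\pi_1(Y)$ has a natural compactification to a closed annulus. The vertices of $\A(Y)$ are the arcs joining its two boundary circles, up to isotopy fixing the endpoints, and edges join arcs with disjoint interiors. The distance between distinct vertices is one more than their crossing number. Here $\pi_Y(a)$ is the set of lifts of $a$ that join the two boundary circles.

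In both cases $\pi_Y(a)$ is a clique. If $a$ and $b$ cut $Y$, we define $d_Y(a,b)$ to be the diameter of $\pi_Y(a)\cup\pi_Y(b)$ in $\A(Y)$.

\p{Basic properties} We will use the following facts. In the last two, $Y$ is not an annulus, $s$ and $t$ are arbitrary vertices of $\A(Y)$, and $d$ is distance in $\A(Y)$.
\begin{enumerate}
\item[(P1)] The function $d_Y$ satisfies the triangle inequality, and $d_Y(a,b)\leq1$ whenever $i(a,b)=0$.
\item[(P2)] A homeomorphism supported in $Y$ preserves $d_Y$ and fixes every curve that does not cut $Y$.
\item[(P3)] The distance between two curves in $\C(Y)$ is at most twice their distance in $\A(Y)$. Also $d(s,t)\leq c_0\log_2(i(s,t)+2)$ for an absolute constant $c_0$.
\item[(P4)] One can compute curves $u,v$ in $Y$ and a number $\lambda>0$ so that the product of Dehn twists $\psi=T_uT_v^{-1}$ satisfies $d(s,\psi^ns)\geq\lambda|n|$ for all $s$ and $n$.
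\end{enumerate}
The first two are immediate. The first part of (P3) is \cite[Lemma 2.2]{MM2}. The second part is the usual logarithmic bound on distance \cite{Hempel}, applied after replacing each arc by a curve in the boundary of a neighborhood of the arc and $\partial Y$.

For (P4), take $u$ and $v$ to fill $Y$, so that $\psi$ is pseudo-Anosov \cite[Theorem 14.1]{FM}. Its stable translation length on $\C(Y)$ is positive \cite{MM1}. When $\xi(Y)\geq2$ this length has an explicit lower bound in terms of the topology of $Y$ \cite{GT}, and for the two surfaces with $\xi(Y)=1$ we fix $\psi$ and a lower bound once and for all. By (P3), half of the bound serves as $\lambda$.

\p{Annuli} Suppose that the multicurves $a$ and $b$ cut an annulus $Y$. We say that representatives of $a$, $b$, and $Y$ are \emph{adapted} if $a$, $b$, and $\partial Y$ are pairwise in minimal position and form no triangle outside $Y$. By such a triangle we mean a disk in the universal cover of $S$ that lies over the closure of $S\setminus Y$ and has one side over each of $a$, $b$, and $\partial Y$. The next lemma is folklore, and we prove it in the appendix.

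\begin{lemma}\label{L:annulus}
Adapted representatives exist. For such representatives, any arcs $\alpha$ of $a\cap Y$ and $\beta$ of $b\cap Y$ satisfy
\[ |\alpha\cap\beta|\leq d_Y(a,b)\leq|\alpha\cap\beta|+5. \]
In particular $d_Y(a,b)\leq i(a,b)+5$. If $T$ is the Dehn twist in $Y$ and $b$ is a curve cutting $Y$, then $d_Y(b,T^nb)\geq|n|$.
\end{lemma}

Together with (P4), this gives one more property, valid for every domain $Y$.
\begin{enumerate}
\item[(P5)] If a curve cuts $Y$, then its images under homeomorphisms supported in $Y$ form a set that is unbounded with respect to $d_Y$.
\end{enumerate}

\subsection{Stage 1: Simultaneous surgery}

Let $\bar a=(a_1,\dots,a_l)$ be a tuple of curves, let $Y$ be a domain, and let $\phi$ be a homeomorphism supported in $Y$. Declare each entry of $\bar a$ to be either \emph{moving} or \emph{stationary}, and let $\bar a'$ be obtained by applying $\phi$ to all of the moving entries. We say that $\bar a$ and $\bar a'$ differ by a \emph{surgery with gap $N$} if
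\[ d_Y(a_i,a_j)\geq N\qquad\text{and}\qquad d_Y(\phi a_i,a_j)\geq N \]
whenever $a_i$ is moving, $a_j$ is stationary, and both cut $Y$. This relation is symmetric, as we see by replacing $\phi$ with $\phi^{-1}$.

\begin{proposition}\label{P:surgery}
Tuples that differ by a surgery with gap $2^{k+1}$ satisfy the same formulas of rank at most $k$.
\end{proposition}

\begin{proof}
We use induction on $k$, treating tuples of all lengths at once. For $k=0$ we must check that equality and adjacency are preserved for each pair of entries. This is clear if both are moving or both are stationary. An entry that does not cut $Y$ is fixed by $\phi$, and so it may be regarded as having the same type as the other one. In the remaining case the two entries have $d_Y\geq2$ before and after the surgery. By (P1) they are neither equal nor adjacent at either time.

Assume the statement for $k$, set $N=2^{k+1}$, and suppose that $\bar a$ and $\bar a'$ differ by a surgery with gap $2N$. A formula of rank at most $k+1$ is a Boolean combination of atomic formulas and formulas $\exists x\,\theta$, where $\theta$ has rank at most $k$. By symmetry it is thus enough to find, for each curve $x$, a curve $x'$ such that $(\bar a,x)$ and $(\bar a',x')$ satisfy the same formulas of rank at most $k$. By the inductive hypothesis, it suffices to connect these two tuples by a sequence of surgeries with gap $N$.

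If $x$ does not cut $Y$, we take $x'=x$. So assume that $x$ cuts $Y$. Let $A$ be the set of stationary entries that cut $Y$, and let $B$ be the set of moving entries that cut $Y$. Say that a curve is \emph{near} a set if its $d_Y$-distance to some element is less than $N$.

If $x$ is not near $B\cup\phi B$, we declare $x$ stationary and take $x'=x$. If $x$ is not near $A\cup\phi^{-1}A$, we declare $x$ moving and take $x'=\phi x$. In either case the extended tuples differ by a surgery with gap $N$.

Suppose finally that $x$ is near both $B\cup\phi B$ and $A\cup\phi^{-1}A$. Each element of $A$ is at distance at least $2N$ from each element of $B\cup\phi B$, so $x$ is not near $A$. By (P2), each element of $B$ is at distance at least $2N$ from each element of $A\cup\phi^{-1}A$, so $x$ is not near $B$. By (P5) there is a homeomorphism $\rho$ supported in $Y$ such that $x'=\rho x$ is not near $A\cup B\cup\phi B$. Consider the sequence
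\[ (\bar a,x),\qquad(\bar a,x'),\qquad(\bar a',x'). \]
The first step is a surgery with gap $N$ in which only the last entry moves. The second step is a surgery with gap $N$ in which the last entry is stationary. This completes the induction.
\end{proof}

\subsection{Stage 2: Reducing intersection}

In order to apply Proposition~\ref{P:surgery} to a solution, we must simplify it without bringing it close to any of the $l$ parameters. We do this by producing $l+1$ simplifications that are far from each other.

\begin{lemma}\label{L:reduce}
There is a constant $c_1\geq8$, computable from $S$, with the following property. Let $l\geq0$ and $N\geq1$ be integers. Suppose that a multicurve $m$ and a curve $b$ cut a domain $Y$ and that $d_Y(m,b)>c_1(l+1)N$. Then there are homeomorphisms $\phi_0,\dots,\phi_l$ supported in $Y$ such that
\begin{enumerate}
\item $i(m,\phi_jb)<i(m,b)$ for all $j$, and
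\item $d_Y(\phi_jb,\phi_{j'}b)\geq2N$ for all $j\neq j'$.
\end{enumerate}
\end{lemma}

\begin{proof}
First suppose that $Y$ is an annulus, and take adapted representatives. By Lemma~\ref{L:annulus}, each arc of $b\cap Y$ crosses each arc of $m\cap Y$ more than $2(l+1)N$ times. Draw the arcs of $m\cap Y$ as vertical segments. Then every arc of $b\cap Y$ winds more than $2(l+1)N$ times around $Y$, and since these arcs are disjoint they all wind in the same direction. Let $T$ be the twist in the opposite direction. For $1\leq n\leq2(l+1)N$, applying $T^n$ to $b$ removes $n$ crossings from each pair of arcs. So we may take $\phi_j=T^{2(j+1)N}$, and (2) follows from Lemma~\ref{L:annulus}.

Now suppose that $Y$ is not an annulus. Let $H$ be the group of orientation-preserving homeomorphisms of $Y$ that preserve each boundary component, taken up to isotopies that may rotate the boundary. By the change of coordinates principle \cite[Section 1.3]{FM}, there are finitely many $H$-orbits of cliques in $\A(Y)$, and we can list representatives. Let $V$ be a finite set of vertices that contains these representatives and the curves $u$ and $v$ of (P4). Let $I$ be the largest intersection number between elements of $V$. We make these choices once for each of the finitely many homeomorphism types of $Y$.

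The inequality $i(T_u^{\pm1}s,t)\leq i(s,t)+i(s,u)\,i(u,t)$ and its analogue for $v$ give, by induction,
\[ i(\psi^ns,t)\leq(1+I)^{2n+1}\qquad\text{for all } s,t\in V\text{ and }n\geq0. \]
Choose $f_1,f_2\in H$ that carry $\pi_Y(b)$ and $\pi_Y(m)$, respectively, into $V$. Set
\[ n=\lceil2N/\lambda\rceil,\qquad \phi_j=f_2^{-1}\psi^{nj}f_1,\qquad E=(1+I)^{2nl+1}. \]
By (P4), any representatives of the $\phi_j$ supported in $Y$ satisfy (2). For all $s\in\pi_Y(b)$ and $t\in\pi_Y(m)$ we have
\[ i(\phi_js,t)\leq E\qquad\text{and}\qquad i(s,t)\geq2^{(d_Y(m,b)-2)/c_0}-2, \]
where the second inequality comes from (P3). Since $\log E$ is at most a computable multiple of $(l+1)N$, we can choose $c_1$ so that $i(s,t)>E+8$.

It remains to choose a representative of $\phi_j$ that does not twist too much near $\partial Y$. Put $b$, $m$, and $\partial Y$ pairwise in minimal position, keeping outside $Y$ those components of $m$ that do not cut it. Say that $b\cap Y$ has $U$ components and $m\cap Y$ has $W$ components. Then $b$ and $m$ cross more than $(E+8)UW$ times in $Y$.

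Choose a collar of $\partial Y$ in $Y$ in which $b$ and $m$ consist of disjoint vertical segments, and let $Y'$ be the closure of the rest of $Y$. Represent $\phi_j$ by a homeomorphism of $Y'$ that puts the image of $b\cap Y'$ in minimal position with $m\cap Y'$. This gives at most $EUW$ crossings in $Y'$. On each boundary circle $\mathbb R/\mathbb Z$ of $Y'$, the homeomorphism has a lift to $\mathbb R$ that moves every point by less than 2. We extend over the collar by interpolating linearly between this lift and the identity. The image of a vertical segment then crosses each vertical segment at most twice. There are at most $2U$ segments of $b$ and $2W$ segments of $m$, so the collar contributes at most $8UW$ crossings. Nothing has changed outside $Y$, and (1) follows.
\end{proof}

\p{Complexity of a solution} We define the \emph{complexity} of a curve $b$ to be the pair
\[ \Big(i(P,b),\ \sum_{j=1}^{\xi}i(q_j,b)\Big), \]
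and we order these pairs lexicographically.

\begin{proof}[Proof of Theorem~\ref{T:efficient}(1)]
Set $N=2^{k+1}$ and take $c\geq2c_1$, so that $K\geq c_1(l+1)N$. Let $b$ be a solution that is not $K$-efficient over $A$. We will show that there are infinitely many solutions and that one of them has smaller complexity than $b$. Both statements of part (1) follow, the first by considering a solution of least complexity.

By assumption $b$ cuts a domain $Y$ such that $d_Y(a,b)>K$ for every $a\in A\cup\mu$ that cuts $Y$. Call a homeomorphism $\phi$ supported in $Y$ \emph{admissible} if $d_Y(a,\phi b)\geq N$ for every $a\in A$ that cuts $Y$. For such $\phi$, the tuples $(b,a_1,\dots,a_l)$ and $(\phi b,a_1,\dots,a_l)$ differ by a surgery with gap $N$. By Proposition~\ref{P:surgery}, the curve $\phi b$ is then a solution. By (P5), this gives infinitely many solutions.

If $P$ cuts $Y$, let $m=P$. Otherwise $Y$ is an annulus about some $p_r$, and we let $m=q_r$. In both cases $d_Y(m,b)>K$, so Lemma~\ref{L:reduce} provides $\phi_0,\dots,\phi_l$. By the triangle inequality, each $a\in A$ that cuts $Y$ has $d_Y(a,\phi_jb)<N$ for at most one $j$. Hence some $\phi_j$ is admissible.

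If $m=P$, then passing from $b$ to $\phi_jb$ lowers the first coordinate of the complexity. If $m=q_r$, then $\phi_j$ fixes every curve of $\mu$ other than $q_r$, so the first coordinate is unchanged and the second is lowered.
\end{proof}

\subsection{Stage 3: The size of an efficient curve}

Fix $A$ and let $L$ be the largest size of a curve in $A\cup\mu$. We extend size additively to multicurves and to boundaries of domains, giving size 0 to the components of $\partial S$.

We will estimate sizes as follows. Given finitely many curves that are pairwise in minimal position, each curve of $\mu$ can be put in minimal position with all of them \cite[Lemma 3.3]{FM}. So if a curve $w$ is homotopic to a loop that runs along these curves and $\partial S$, covering each segment at most $t$ times, then $\|w\|$ is at most $t$ times the sum of their sizes.

We will also use the tight geodesics of Masur and Minsky \cite[Lemma 4.5]{MM2}. If $X$ is a domain with $\xi(X)\geq2$, then any two curves at distance $n$ in $\C(X)$ are the ends of a sequence of multicurves $\sigma_0,\dots,\sigma_n$ in $X$ with two properties. First, for $i\neq j$ each curve of $\sigma_i$ is at distance $|i-j|$ from each curve of $\sigma_j$. Second, for $0<j<n$ each curve of $\sigma_j$ lies in the boundary of a regular neighborhood of $\sigma_{j-1}\cup\sigma_{j+1}$, when these are in minimal position.

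Let $X$ be a domain that is not an annulus, and let $b$ be a vertex of $\C(X)$. We say that $b$ is \emph{$K$-efficient in $X$} if the condition defining $K$-efficiency over $A$ holds for all domains $Y\subseteq X$ cut by $b$. For $K\geq1$ define
\[ F_1(K)=3(300K)^{4K},\qquad F_r(K)=3\big(3rF_{r-1}(5K)\big)^{4K}\quad(r\geq2). \]

\begin{lemma}\label{L:size}
If $b$ is $K$-efficient in $X$, then $\|b\|\leq F_{\xi(X)}(K)\,(L+\|\partial X\|)$.
\end{lemma}

\begin{proof}
Write $\Lambda=L+\|\partial X\|$ and $r=\xi(X)$. We will find a short path in $\C(X)$ from a small curve to $b$, and then control the growth of size along the path by induction on $r$.

Since $b$ cuts $X$, some $a\in A\cup\mu$ cuts $X$ and has $d_X(a,b)\leq K$. If $a$ lies in $X$, set $v_0=a$. Otherwise take an arc $s$ of $a\cap X$, and let $v_0$ be a boundary component of a regular neighborhood of $s\cup\partial X$ that is a vertex of $\C(X)$. In either case $\|v_0\|\leq2\Lambda$ and $d_X(v_0,b)\leq K+1$. By (P3), the distance $n$ from $v_0$ to $b$ in $\C(X)$ is at most $4K$.

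\p{The base case} Suppose $r=1$, and let $v_0,\dots,v_n=b$ be a geodesic in the Farey graph $\C(X)$. Fix $1\leq j\leq n$ and let $Y$ be the annulus about $v_{j-1}$. The curves $v_j,\dots,v_n$ all cut $Y$, and consecutive ones have $d_Y\leq7$ by Lemma~\ref{L:annulus}. By the efficiency of $b$, some $a'\in A\cup\mu$ therefore cuts $Y$ and satisfies
\[ D=d_Y(a',v_j)\leq K+7n\leq29K. \]
Take adapted representatives of $a'$, $v_j$, and $Y$. Put $\partial X$ in minimal position with $a'$ and disjoint from $v_j\cup Y$. The closure $\Pi$ of $X\setminus Y$ consists of one or two pairs of pants. Let $\alpha$ be the union of one arc of $a'\cap Y$ with the one or two arcs of $a'\cap\Pi$ that continue it, and let
\[ \Gamma=\partial X\cup\partial Y\cup\alpha. \]

We count the crossings of $v_j$ with $\Gamma$. The curve $v_j$ has at most two arcs in $Y$ and at most two in $\Pi$. So it crosses $\partial Y$ at most four times, and by Lemma~\ref{L:annulus} it crosses $\alpha\cap Y$ at most $2D$ times. In $\Pi$ the arcs of $v_j$ and of $\alpha$ form no bigons and no triangles with the boundary, so they are in minimal position. Two essential arcs in minimal position in a pair of pants cross at most twice. Altogether $|v_j\cap\Gamma|\leq2D+12$.

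Both components of $\partial Y$ meet $\alpha$. Hence each component of $X$ cut along $\Gamma$ is either a disk or an annulus with a component of $\partial X$ as one boundary circle. As $v_j$ misses $\partial X$, each arc of $v_j\setminus\Gamma$ is parallel to an arc in the boundary of its region, and this arc covers each edge of $\Gamma$ at most twice. It follows that
\[ \|v_j\|\leq2(2D+12)\big(\Lambda+2\|v_{j-1}\|\big). \]
Thus $\Lambda+\|v_j\|\leq300K(\Lambda+\|v_{j-1}\|)$. Since $\Lambda+\|v_0\|\leq3\Lambda$ and $n\leq4K$, we get $\|b\|\leq F_1(K)\Lambda$.

\p{The inductive step} Suppose $r\geq2$, and let $\sigma_0,\dots,\sigma_n$ be a tight geodesic from $v_0$ to $b$. Fix $1\leq j\leq n$ and a curve $v\in\sigma_j$. Cut $X$ along $\sigma_{j-1}$ and let $Z$ be the component containing $v$. Then $v$ is a vertex of $\C(Z)$, and
\[ 1\leq\xi(Z)<r,\qquad\|\partial Z\|\leq\|\partial X\|+2\|\sigma_{j-1}\|. \]

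We claim that $v$ is $5K$-efficient in $Z$. Let $Y\subseteq Z$ be a domain cut by $v$, and note that $\sigma_{j-1}$ does not cut $Y$. If $j<n$ then $\sigma_{j+1}$ cuts $Y$, for otherwise a regular neighborhood of $\sigma_{j-1}\cup\sigma_{j+1}$, and hence $v$, would miss $Y$. For $i\geq j+2$ the multicurve $\sigma_i$ cuts $Y$ as well. Indeed, $Y$ contains a vertex of $\C(X)$, and no such vertex is disjoint from both $\sigma_{j-1}$ and $\sigma_i$. So all of $\sigma_j,\dots,\sigma_n$ cut $Y$, and (P1) gives $d_Y(v,b)\leq n\leq4K$. The claim now follows from the efficiency of $b$ and the triangle inequality.

The multicurve $\sigma_j$ has at most $r$ components, and $F_r$ increases with $r$. So by induction
\[ \|\sigma_j\|\leq rF_{r-1}(5K)\big(\Lambda+2\|\sigma_{j-1}\|\big). \]
Thus $\Lambda+\|\sigma_j\|\leq3rF_{r-1}(5K)(\Lambda+\|\sigma_{j-1}\|)$, and as before we get $\|b\|\leq F_r(K)\Lambda$.
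\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:efficient}(2)]
Lemma~\ref{L:size} with $X=S$ gives $\|b\|\leq F_\xi(K)L$. By induction on $r$, the number $\log_2F_r(K)$ is at most $K^{r+1}$ times a computable function of $r$. We absorb this function and the sizes of the curves of $\mu$ into $c$.
\end{proof}

\subsection{From efficient solutions to running time}\label{S:time}

Theorem~\ref{T:efficient} is now proved. It remains to say how curves are listed and to estimate the cost of the algorithm.

Put the curves of $\mu$ in minimal position, and fix a triangulation of $S$ that contains them in its 1-skeleton. Let $w(b)$ be the least number of points in which a normal representative of $b$ meets the edges. If there are $e$ edges, then
\[ \|b\|\leq w(b)\leq(2e+1)\|b\|. \]
For the second inequality, note that $\mu$ cuts $b$ into $\|b\|$ arcs lying in disks and peripheral annuli. We can push these arcs close to $\mu$, after which the interior of each one crosses each edge at most twice. In particular, we can list the curves of bounded size by listing normal curves.

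We record a normal curve by its normal coordinates, written in binary. In time polynomial in the length of this data one can decide whether a vector represents a curve, compute the intersection number of two curves, and decide whether two curves are isotopic \cite{AHT,Lackenby}.

\begin{proof}[Proof of Theorem~\ref{T:complexity}]
By Proposition~\ref{P:hard}, we only need the upper bound. In polynomial time we rewrite a sentence of length $n$ as
\[ Q_1x_1\cdots Q_kx_k\ \theta(x_1,\dots,x_k), \]
where $k\leq n$, each $Q_j$ is a quantifier, and $\theta$ has no quantifiers. Theorem~\ref{T:efficient} gives a number $M$ with $\log M=2^{O(k)}$ and the following property. If a formula of rank less than $k$ has fewer than $k$ parameters, all with $w\leq M^{j-1}$, and if it has a solution, then it has a solution with $w\leq M^j$. Applying this to the formula following $Q_jx_j$ or to its negation, we see that the truth of the sentence does not change if each $x_j$ is restricted to curves with $w\leq M^j$.

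An alternating machine can now choose the coordinates of $x_1,\dots,x_k$ in turn, existentially or universally according to $Q_j$, discarding vectors that do not represent curves in the allowed range. Each vector has $2^{O(n)}$ bits. The machine then evaluates $\theta$. It takes time $2^{O(n)}$ and makes at most $n$ alternations.
\end{proof}

\appendix

\section{Twisting in an annulus}

\begin{proof}[Proof of Lemma~\ref{L:annulus}]
Among all representatives with $a$, $b$, and $\partial Y$ pairwise in minimal position and with no triple points, choose one that maximizes $|a\cap b\cap Y|$. Suppose there is a triangle outside $Y$. Since there are no bigons, any lift of $a$ or $b$ that enters the triangle cuts off a smaller one. So an innermost triangle is a complementary region of the preimage of $a\cup b\cup\partial Y$. Its three sides have different types, and so it embeds in $S$. Pushing $\partial Y$ across it preserves minimal position and moves a crossing into $Y$, a contradiction. Thus the representatives are adapted.

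Now take any adapted representatives. The annulus $Y$ lifts homeomorphically to $\hat S$. Let $\hat\alpha$ and $\hat\beta$ be the lifts of $a$ and $b$ that extend $\alpha$ and $\beta$. On each side of $Y$, each of these lifts first traverses the adjacent component of the preimage of $S\setminus Y$. They do not cross there, since a first crossing would give a triangle. Each lift then passes through a noncompact lift of $\partial Y$ into a simply connected region that it never leaves. As there are no bigons, they cross at most once in such a region. Hence
\[ |\alpha\cap\beta|\leq|\hat\alpha\cap\hat\beta|\leq|\alpha\cap\beta|+2. \]
The lifts are in minimal position, so their distance in $\A(Y)$ is $|\hat\alpha\cap\hat\beta|+1$, unless they are disjoint and represent the same vertex. Since $\pi_Y(a)$ and $\pi_Y(b)$ are cliques, $d_Y(a,b)$ exceeds this distance by at most 2. This gives the stated inequalities.

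For the last statement, represent $T^nb$ by twisting a parallel copy of $b$ inside $Y$. The two curves are in minimal position \cite[Proposition 3.2]{FM} and have no crossings outside $Y$, so they are adapted. Each arc of one crosses each arc of the other $|n|$ times in $Y$, and so $d_Y(b,T^nb)\geq|n|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHT} I. Agol, J. Hass, and W. Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{ABG} T. Aougab, I. Biringer, and J. Gaster. Determining the finite subgraphs of curve graphs. arXiv:1702.04757.

\bibitem{AL} J. Aramayona and C. J. Leininger. Exhausting curve complexes by finite rigid sets. \emph{Pacific J. Math.} 282 (2016).

\bibitem{BW} M. C. Bell and R. C. H. Webb. Polynomial-time algorithms for the curve graph. arXiv:1609.09392.

\bibitem{BCG} E. A. Bering IV, G. Conant, and J. Gaster. On the complexity of finite subgraphs of the curve graph. arXiv:1609.02548.

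\bibitem{BMM} J. Birman, D. Margalit, and W. Menasco. Efficient geodesics and an effective algorithm for distance in the complex of curves. \emph{Math. Ann.} 366 (2016).

\bibitem{CR} Y.-E. Choi and K. Rafi. Comparison between Teichm\"uller and Lipschitz metrics. \emph{J. Lond. Math. Soc.} 76 (2007).

\bibitem{DKN} V. Disarlo, T. Koberda, and J. de la Nuez Gonz\'alez. The model theory of the curve graph. arXiv:2008.10490.

\bibitem{EF} H.-D. Ebbinghaus and J. Flum. \emph{Finite Model Theory}. Springer, 1995.

\bibitem{FM} B. Farb and D. Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.

\bibitem{FR} J. Ferrante and C. W. Rackoff. \emph{The Computational Complexity of Logical Theories}. Lecture Notes in Math. 718, Springer, 1979.

\bibitem{GT} V. Gadre and C.-Y. Tsai. Minimal pseudo-Anosov translation lengths on the complex of curves. \emph{Geom. Topol.} 15 (2011).

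\bibitem{HKLV} M. Hannula, J. Kontinen, M. L\"uck, and J. Virtema. On quantified propositional logics and the exponential time hierarchy. In \emph{Proceedings of GandALF 2016}, EPTCS 226.

\bibitem{Hempel} J. Hempel. 3-manifolds as viewed from the curve complex. \emph{Topology} 40 (2001).

\bibitem{Lackenby} M. Lackenby. Some fast algorithms for curves in surfaces. arXiv:2401.16056.

\bibitem{Leasure} J. P. Leasure. \emph{Geodesics in the complex of curves of a surface}. PhD thesis, University of Texas at Austin, 2002.

\bibitem{MM1} H. A. Masur and Y. N. Minsky. Geometry of the complex of curves I: Hyperbolicity. \emph{Invent. Math.} 138 (1999).

\bibitem{MM2} H. A. Masur and Y. N. Minsky. Geometry of the complex of curves II: Hierarchical structure. \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{Shackleton} K. J. Shackleton. Tightness and computing distances in the curve complex. \emph{Geom. Dedicata} 160 (2012).

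\bibitem{Watanabe} Y. Watanabe. Intersection numbers in the curve complex via subsurface projections. \emph{J. Topol. Anal.} 9 (2017).

\bibitem{Webb} R. C. H. Webb. Combinatorics of tight geodesics and stable lengths. \emph{Trans. Amer. Math. Soc.} 367 (2015).

\end{thebibliography}

\end{document}
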